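# Directed Feedback Vertex Set in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides in time $2^{O(k)}(n+m)$ whether a digraph with $n$ vertices and $m$ arcs can be made acyclic by deleting $k$ vertices. The same bound holds for deleting arcs. All previous algorithms, beginning with that of Chen, Liu, Lu, O'Sullivan and Razgon (2008), have a factor $k!$ in their running time, and it was open whether even $2^{o(k\log k)}n^{O(1)}$ is possible. The proof is an encoding argument: given any feedback vertex set $W$, some minimum feedback vertex set has an efficiently decodable description of $O(|W|)$ bits. The exponent is optimal up to a constant factor unless FPT = W[1].

## 1. Introduction

A *feedback vertex set* (FVS) of a digraph is a set of vertices that meets every directed cycle. Directed Feedback Vertex Set (DFVS) asks for an FVS of size at most $k$. Directed Feedback Arc Set (DFAS) is the same problem with arcs in place of vertices.

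### Previous results

The known bounds for general digraphs are the following.

| Authors | Running time |
|---|---|
| Chen, Liu, Lu, O'Sullivan and Razgon [3] | $4^k k!\,n^{O(1)}$ |
| Lokshtanov, Ramanujan and Saurabh [9] | $O(4^k k!\,k^5(n+m))$ |
| Xiong and Xiao [13] | $k!\,2^{o(k)}(n+m)$ |

The factorial comes from trying all orderings of a known FVS. Whether it can be avoided is a central open problem in parameterized complexity [1, 10]. Lokshtanov, Saurabh and Xue [10] recently gave single-exponential algorithms for planar digraphs. They record that for general digraphs even $2^{o(k\log k)}n^{O(1)}$ remained open.

The same gap appears in parameterized approximation. Esmer and Kulik [4] combine an exact $c^k n^{O(1)}$ algorithm for a vertex deletion problem with a sampling step to obtain faster approximation algorithms. They treat feedback vertex sets in undirected graphs and in tournaments. For general digraphs there was no $c^k n^{O(1)}$ exact algorithm to start from. The best ratio known in single-exponential time was $2$, due to Lokshtanov, Misra, Ramanujan, Saurabh and Zehavi [8].

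### New results

**Theorem 1.** *DFVS and DFAS can be solved deterministically in time $2^{O(k)}(n+m)$ and polynomial space.*

The algorithm tries all bit strings in the following theorem.

**Theorem 2.** *There is a deterministic algorithm, the decoder, that takes a digraph $G$, a nonempty FVS $W$ of $G$, and a string of at most $40000|W|$ bits, and runs in time $O(|W|^{c}(n+m))$ for an absolute constant $c$. For every $G$ and $W$, some such string makes it output a minimum FVS of $G$.*

We have not optimized the constant, and the algorithm is not practical.

The usual argument against running time $2^{o(k)}n^{O(1)}$ assumes the Exponential Time Hypothesis, which recent manuscripts claim to refute (see [7]). We therefore record the following short consequence of a gadget of Kundu et al. [6].

**Proposition 3.** *Unless FPT = W[1], DFVS has no algorithm with running time $2^{k/g(k)}n^{O(1)}$, where $g\ge1$ is computable, nondecreasing and unbounded.*

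### Idea of the proof

We fix an optimal solution $X$ and describe it piece by piece, roughly in the order of a depth-first search of $G-X$. If a vertex $v$ reaches no vertex of $W$ in $G-X$, then the part of $X$ that it runs into is an important separator, which costs two bits per vertex. The difficulty is to find such vertices $v$. Naming them costs $\log k$ bits each. Walking to them is obstructed by vertices of $X$ that are still unknown, and one unknown vertex can obstruct many walks.

Two ideas overcome this.

1. We describe a tree that contains $\Omega(p)$ of the vertices of $W\cup X$ reached by $v$, without saying where they are. For large $p$, this takes far fewer than $p$ bits (Section 4).
2. We recurse on the leaves of the tree that lead to large subproblems. After that, the whole tree can be labelled with a promise that it leads only to small subproblems. When later searches meet the same unknown vertices again, this promise lets them descend to a smaller scale (Section 5).

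Each vertex of $W\cup X$ pays $O(2^{-j/4})$ bits at scale $2^j$, so it pays $O(1)$ bits in total.

Iterative compression is due to Reed, Smith and Vetta [12]. Section 3 is a self-contained version of standard material on important separators and closest sets [2, 3, 5, 11]. Sections 4 and 5 are new. Apart from Menger's theorem and maximum flow, the only outside result used for Theorem 1 is a reduction from [9], which saves a factor of $n$. Logarithms are base 2.

## 2. Setup

Let $G=(V,A)$ and $W$ be as in Theorem 2. We call the vertices of $W$ *terminals*.

**Bounded out-degree.** We may assume that every vertex has out-degree at most 2 and every terminal has out-degree exactly 1. To arrange this, first drop from $W$ all vertices without outgoing arcs. Then, for each vertex $v$ with arcs to $u_1,\dots,u_d$, replace these arcs by a path $v\to v_1\to\dots\to v_d$ on new vertices, together with the arcs $v_a\to u_a$.

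Every FVS of the old graph is an FVS of the new one. Conversely, an FVS of the new graph yields one of the old graph when each $v_a$ is replaced by $v$. So the optimum is unchanged. The new graph has size $O(n+m)$.

**The solution.** Let $D$ be $G$ without the arcs that leave $W$. It is acyclic. Fix a numbering $\operatorname{pos}$ of $V$ that increases along the arcs of $D$, and write $\operatorname{pos}(S)=\sum_{x\in S}\operatorname{pos}(x)$.

Among the minimum feedback vertex sets of $G$, fix one, $X$, that maximizes $\operatorname{pos}(X)$. It may contain terminals. Let $H$ be $G$ without the arcs that leave $X$. It is also acyclic.

An *event* is a vertex of $W\cup X$. There are at most $2|W|$ events. A terminal is *open* if it is not in $X$.

**Encoder and decoder.** An encoder who knows $X$ sends bits to a decoder who knows only $G$, $W$ and $\operatorname{pos}$. All arbitrary choices below are made by a fixed rule, so that both make them in the same way.

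A set $U\subseteq V$ is *closed* if no arc of $H$ leaves it. At all times the decoder knows a closed set $U$, initially empty, and the set $X\cap U$. Relative to the current $U$, define:

- $R(v)$, the set of vertices reachable from $v$ in $H-U$. It contains $v$, unless $v\in U$, in which case it is empty.
- $E(v)$, the set of events in $R(v)$, and its *size* $s(v)=|E(v)|$.
- The *height* $h(v)$, the least integer $j\ge0$ such that $s(t)<2^j$ for every open terminal $t\in R(v)$.

To *clear* $v$ means to let the decoder learn $X\cap R(v)$ and then add $R(v)$ to $U$. The decoder can compute $R(v)$ from $X\cap R(v)$, and the new set $U$ is closed. In particular, if the decoder is told that $s(v)=0$, it can clear $v$ unaided.

We use the following facts without further comment.

- When $U$ grows to a closed set $U'$, the set $R(v)$ becomes $R(v)\setminus U'$. Hence sizes and heights never increase.
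- If $z\in R(v)$, then $h(z)\le h(v)$.
- If $s(v)<2^j$, then $h(v)\le j$.
- We have $h(v)=0$ exactly when $R(v)$ contains no open terminal.
- If a path of $D-U$ starts in $R(v)$, then it stays in $R(v)$ up to and including its first vertex in $X$.

## 3. Closest sets and probe trees

In this section, sets and paths lie in $D-U$ unless stated otherwise. Paths may have length zero.

A set $C$ *separates* a set $B$ if every path from $B$ to $W$ meets $C$. This relation is transitive. A set $C$ is *linked* if there are $|C|$ vertex-disjoint paths from $C$ to $W$; we call these paths a *linkage*. It is *closest* if the only set of size at most $|C|$ that separates $C$ is $C$ itself. By Menger's theorem, closest sets are linked.

**Lemma 4.**

*(a) Every linked set $C$ is separated by a closest set $C'$ of the same size. Such a set and a linkage of $C$ can be found in time $O(|W|(n+m))$.*

*(b) If $C$ is closest and $c\in C\setminus W$, then $c$ has two out-neighbours $y_0,y_1\notin C$, and $(C\setminus\{c\})\cup\{y_0,y_1\}$ is linked.*

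*(c) Every set $S\subseteq X\setminus U$ is closest.*

*Proof.* We begin with an observation. Suppose $C$ is linked, $C'$ separates $C$, and $|C'|\le|C|$. Then $C'$ consists of exactly one vertex from each path of a linkage of $C$. So $C'$ is linked and has the same size as $C$, and $\operatorname{pos}(C')>\operatorname{pos}(C)$ unless $C'=C$.

(a) Among the sets of size $|C|$ that separate $C$, take one that maximizes $\operatorname{pos}$. It is closest, by the observation and transitivity. It is the minimum vertex cut nearest to $W$, which is read off the residual network of a maximum flow. The flow has value at most $|W|$.

(b) Let $B$ be obtained from $C$ by replacing $c$ with its out-neighbours. Then $|B|\le|C|+1$, and every set that separates $B$ also separates $C$. The set $C$ does not separate $B$: in a linkage of $C$, the path from $c$ avoids $C$ after its first vertex. As $C$ is closest, every set that separates $B$ has size at least $|C|+1$. Hence $|B|=|C|+1$ and $B$ is linked.

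(c) Let $S'$ separate $S$. We claim that $X'=(X\setminus S)\cup S'$ is an FVS of $G$. A cycle that avoids $X'$ contains a vertex of $S$. It cannot meet $U$, because it would have to leave $U$, and every arc of $G$ leaving $U$ has its tail in $X\cap U\subseteq X'$. Follow the cycle from a vertex of $S$ to the first terminal. This is a path of $D-U$ that avoids $S'$, a contradiction.

Since $X$ is minimum, $|S'|\ge|S|$, and so $S$ is linked. If $|S'|=|S|$, then $X'$ is minimum and $S'$ is disjoint from $X\setminus S$. The observation and the choice of $X$ then give $S'=S$. ∎

A *probe tree* at $v$ is an out-tree in $D-U$ with root $v$ whose leaf set $C$ is linked and separates $\{v\}$. It has at most $|W|$ leaves. The tree path from $v$ to an internal vertex avoids $C$, so we have:

> **(T)** Every path from a vertex of the tree to $W$ meets $C$.

If $s(v)\ge1$, then the single vertex $v$ is a probe tree. Indeed, a path of $H-U$ from $v$ to its first event is a path of $D-U$. That event is a terminal, or it has a path to a terminal by Lemma 4(c).

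We grow probe trees by two operations. Neither requires knowledge of $X$.

- **Push.** Take $C'$ and a linkage of $C$ from Lemma 4(a). Prolong each leaf along its linkage path up to $C'$. The leaf set is now closest.
- **Split.** If the leaf set is closest and the leaf $c$ is not a terminal, append the arcs $cy_0$ and $cy_1$ from Lemma 4(b).

Both operations produce probe trees. The new leaf set is linked and separates the old one, so we only need to check that no appended vertex was already in the tree. Every appended vertex starts a path to $W$ that avoids the old leaf set $C$. For a push, take the rest of its linkage path. For a split, take its path in the new linkage, which avoids $C\setminus\{c\}$ by disjointness and avoids $c$ by acyclicity. By (T), such a vertex is not in the old tree.

The next lemma is the usual $4^s$ bound on important separators, in our language.

**Lemma 5.** *If $s(v)\ge1$ and $h(v)=0$, then $v$ can be cleared with at most $2s(v)$ bits.*

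*Proof.* Put $S=X\cap R(v)$. There is no open terminal in $R(v)$, so $S=E(v)$ and $S$ separates $R(v)$. Starting from $v$, we maintain a probe tree with no internal vertex in $S$. Such a tree lies inside $R(v)$.

We first show that a push preserves this property. After the push, let $S_0$ be the set of internal vertices in $S$, and let $C_0$ be the set of leaves outside $R(v)$. The appended paths are disjoint and start in $R(v)$, and each one that ends in $C_0$ contains a vertex of $S_0$. Thus $|C_0|\le|S_0|$.

The set $S'=(S\setminus S_0)\cup C_0$ separates $S$. To see this, take a path from $S$ to $W$, and let $x$ be its last vertex in $S$. If $x\notin S_0$, we are done. Otherwise, by (T), the path meets a leaf $c$ after $x$. The rest of the path avoids $S$, so $c\notin R(v)$, that is, $c\in C_0$. Lemma 4(c) now gives $S'=S$. Since $C_0$ is disjoint from $S$, it follows that $S_0=\emptyset$.

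Now repeat the following step. Push, and choose a leaf not yet known to be in $X$; stop if there is none. The encoder sends one bit saying whether this leaf is in $X$. If it is not, then it is not a terminal either, and we split it.

A leaf in $X$ remains a leaf. The leaf set is linked and is separated by $S$, so there are never more than $|S|$ leaves. Hence each of the two answers occurs at most $|S|$ times.

At the end, the leaf set $C$ is contained in $S$. Every $x\in S\setminus C$ is reached from $v$ by a path that avoids $C$, so $C$ separates $S$. By Lemma 4(c), $C=S$. ∎

## 4. Finding many events cheaply

Call a path of $D-U$ *good for $v$* if it starts in $R(v)$ and contains an event. The first event on a good path belongs to $E(v)$.

**Lemma 6.** *Let $s(v)\ge1$, and let $i\ge1$ be an integer known to the decoder. The encoder can describe a probe tree $T$ at $v$ and a list of $p\ge1$ vertex-disjoint directed paths in $T$ with the following properties, where*
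$$j=\min\{i-1,\lfloor\log p\rfloor\}.$$

*(a) At least $p/4$ of the paths are good for $v$.*

*(b) The tree has at most $16p\,2^j$ leaves.*

*(c) The description has at most $10p\,2^{-j/2}$ bits.*

*Proof.* We grow the tree in rounds. At the start of a round, the decoder knows a nonempty set $B$ of leaves, at least half of which lie in $R(v)$. Initially the tree is the single vertex $v$, and $B=\{v\}$.

In a round, put $p=|B|$, define $j$ from $p$ as in the statement, and put $d=j+3$. Perform $d$ sweeps. A sweep handles, one at a time, the leaves that lie at or below $B$ when the sweep starts. To handle such a leaf, push, and then split the leaf that now ends its branch, unless that leaf is a terminal.

After the sweeps, every tree path from a vertex of $B$ to a leaf either has exactly $d$ branching vertices, or has fewer and ends in a terminal. For $b\in B$ and $u\in\{0,1\}^d$, let $P(b,u)$ be the path from $b$ to a leaf that follows the bits of $u$ at successive branching vertices. Paths from different vertices of $B$ are disjoint.

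Let $B^*=B\cap R(v)$. The encoder sends one bit to say which of two cases holds.

*Stop.* For some $u$, the path $P(b,u)$ contains an event for at least half of the vertices $b\in B^*$. The encoder sends $u$. The output is the current tree and the paths $P(b,u)$ for $b\in B$. This gives (a).

*Continue.* There is no such $u$. The encoder sends $B^*$, using $p$ bits. The next set $B$ consists of all leaves at or below $B^*$.

In the second case, there are at most $|B^*|2^d$ such leaves. For more than half of the pairs $(b,u)\in B^*\times\{0,1\}^d$, the path $P(b,u)$ contains no event. These paths have $d$ branching vertices, so they end in distinct leaves, and those leaves lie in $R(v)$. The invariant is therefore preserved. Since $p/2\le|B^*|\le p$, the new size $p^+$ satisfies
$$2p\,2^j<p^+\le8p\,2^j. \tag{1}$$
The sizes more than double and never exceed $|W|$, so the process stops.

From now on, $p$ and $j$ refer to the last round. The sizes of all rounds sum to at most $2p$, and every round has $2^d\le8\cdot2^j$. This proves (b).

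The last round uses $j+4\le4\cdot2^{j/2}\le4p\,2^{-j/2}$ bits. If there are earlier rounds, let $p'$ and $j'$ be the parameters of the last but one. The earlier rounds use at most $4p'$ bits in total.

We claim that $j\le2j'+3$. This is clear if $j'=i-1$. Otherwise $p'<2^{j'+1}$, and (1) gives $p<2^{2j'+4}$, which proves the claim. Using (1) again,
$$4p'<2p\,2^{-j'}\le4\sqrt2\,p\,2^{-j/2}<6p\,2^{-j/2}.$$
This proves (c). ∎

We also need a simple code for sparse subsets.

**Lemma 7.** *Suppose the decoder knows a list of $N$ items and an integer $a\ge0$. Then any $r$ of the items can be specified with $\lceil N/2^a\rceil+r(a+1)$ bits.*

*Proof.* Cut the list into blocks of length $2^a$. In each block, send every chosen item as a 1 followed by its $a$-bit offset. End the block with a 0. ∎

## 5. The recursion

A *task* is a triple $(v,i,\lambda)$ known to the decoder, where $v$ is a vertex, $i\ge0$ is an integer, and $\lambda:V\to\{0,\dots,i\}$ is a labelling. The task is *valid* if
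$$h(z)\le\lambda(z)\qquad\text{for all }z\in R(v).$$
In a valid task, every open terminal $t\in R(v)$ has $s(t)<2^i$. Nothing is required of the labels outside $R(v)$.

Put $f(i)=\sum_{a=0}^{i-1}2^{-a/4}$. Then $0\le f(i)<7$, and
$$f(i)-f(j)\ge2^{-j/4}\qquad\text{for }j<i. \tag{2}$$
The *potential* of a task is
$$\Phi(v,i,\lambda)=\sum_{e\in E(v)}\Bigl(2+f(i)+f(\lambda(e))\Bigr)-\sqrt{s(v)}.$$
It lies between $s(v)$ and $16s(v)$.

**Lemma 8.** *If $(v,i,\lambda)$ is valid and $s(v)\ge1$, then $v$ can be cleared with at most $1200\,\Phi(v,i,\lambda)$ bits.*

*Proof.* The procedure sends some bits and makes recursive calls on valid tasks. Before each call, the encoder sends one bit saying whether the vertex of that task has size 0. If it does, the decoder clears the vertex unaided and the call is skipped. A skipped task has potential 0.

Define the *overhead* as the number of bits sent outside the recursive calls. Define the *gain* as $\Phi(v,i,\lambda)$ minus the total potential of the calls, each evaluated at the moment it is made. We will show that
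$$2\le\text{overhead}\le1200\cdot\text{gain}. \tag{3}$$
Potentials are nonnegative, so the lemma then follows by induction on $\lfloor1200\,\Phi\rfloor$.

The encoder first sends two bits that identify one of three cases.

**Case 0: $h(v)=0$.** Apply Lemma 5. The overhead is at most $2+2s(v)\le4s(v)$, and the gain is at least $s(v)$.

In the other two cases, $i\ge h(v)\ge1$. Apply Lemma 6 to obtain $T$, the paths, and the numbers $p$ and $j$. Note that $j<i$ and $2^j\le p$. The first events of the good paths are at least $p/4$ distinct members of $E(v)$. Either at least $p/8$ of them have label $i$, or at least $p/8$ have a smaller label.

**Case A: at least $p/8$ of these events have label $i$.**

We will lower the labels on the whole tree. Put
$$\lambda'(z)=\begin{cases}\min\{\lambda(z),j\}&\text{if }z\in V(T),\\ \lambda(z)&\text{otherwise.}\end{cases}$$
Call a leaf $c$ of $T$ *high* if currently $c\in R(v)$ and $h(c)>j$. A high leaf has size at least $2^j$ and is not in $X$. A leaf that is not high never becomes high.

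*Claim 1. At any time, if $z\in V(T)\cap R(v)$ and $R(z)$ contains no high leaf, then $h(z)\le j$.*

Let $t\in R(z)$ be an open terminal, and take a path from $z$ to $t$ in $H-U$. Its part up to the first terminal is a path of $D-U$. Property (T) persists when $U$ grows, so this part contains a leaf $c$. As $c\in R(z)$ is not high and $t\in R(c)$, we get $s(t)<2^j$. This proves Claim 1.

Before clearing anything, sort the leaves by increasing value of the *key* $\min\{s(c),2^i\}$. Break ties by decreasing $\operatorname{pos}$.

*Claim 2. If $c\in R(v)$ and $c'\in R(c)$ are distinct leaves, then $c'$ precedes $c$.*

We have $s(c')\le s(c)$. Take a path from $c$ to $c'$ in $H-U$. If none of its arcs leaves a terminal, then it is a path of $D$, and $\operatorname{pos}(c')>\operatorname{pos}(c)$. Otherwise it leaves some open terminal $t\in R(v)$. Since $H$ is acyclic, $s(c')<s(t)\le\min\{s(c),2^i\}$, so $c'$ has the smaller key. This proves Claim 2.

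*The calls.* Scan the leaves in the sorted order, and clear each one that is high at its turn. Let these leaves be $c_1,\dots,c_r$. Let $s_1,\dots,s_r\ge2^j$ be their sizes at their turns. We clear $c_a$ as follows.

- If $c_a$ is not a terminal, call $(c_a,i,\lambda')$ with the label of $c_a$ reset to $i$. Here $c_a$ is not an event, so the reset does not affect the potential.
- If $c_a$ is a terminal, it is open and has a unique out-neighbour $y$ in $G$. Call $(y,i,\lambda')$, and then add $c_a$ to $U$.

By Claim 2, no leaf in $R(c_a)\setminus\{c_a\}$ is high at this time. No other vertex of $R(c_a)$ reaches $c_a$ in $H$. So the call is valid by Claim 1. In both cases its potential is at most
$$\sum_{e\in E(c_a)}\Bigl(2+f(i)+f(\lambda'(e))\Bigr)-\sqrt{s_a}.$$
In the second case this holds because the omitted event $c_a$ contributes at least 2, while $\sqrt{s_a}-\sqrt{s_a-1}\le1$.

After the scan, no leaf is high. By Claim 1 the task $(v,i,\lambda')$ is now valid, and we finish by calling it. Let $s_0$ be the size of $v$ at that time.

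*The gain.* The sets $E(c_a)$ at their turns, together with the final set $E(v)$, partition the original set $E(v)$. At least $p/8$ events have their label lowered from $i$ to $j$. By (2),
$$\text{gain}\ge\frac p8\,2^{-j/4}+\sum_{a=0}^r\sqrt{s_a}-\sqrt{s_0+\dots+s_r}.$$
The expression $\sqrt x+\sqrt y-\sqrt{x+y}$ is nonnegative and nondecreasing in each variable. For $x,y\ge2^j$, it is at least $(2-\sqrt2)2^{j/2}$. Writing $r'=\max\{r-1,0\}$, we obtain
$$\text{gain}\ge\frac p8\,2^{-j/4}+\frac{r'}2\,2^{j/2}. \tag{4}$$

*The overhead.* The encoder knows the effect of every call in advance, so it can send $c_1,\dots,c_r$ before the first call. By Lemma 6(b) and Lemma 7 with $a=2j$, the set of these leaves costs at most $17p\,2^{-j}+r(2j+1)$ bits.

Their order costs at most $2j+5$ further bits per leaf. If $j=i-1$, send the key of each chosen leaf, which takes $j+2$ bits. Otherwise $p<2^{j+1}$, so $T$ has fewer than $2^{2j+5}$ leaves, and we send the rank of each chosen leaf.

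Add the two bits for the case, the description from Lemma 6, and one bit before each of the $r+1$ calls. Using $4j+7\le8\cdot2^{j/2}$ and $1\le2^{j/2}\le p\,2^{-j/2}$, we get
$$\text{overhead}\le30p\,2^{-j/2}+r(4j+7)\le38p\,2^{-j/2}+8r'\,2^{j/2}.$$
By (4), this is at most $304$ times the gain.

**Case B: at least $p/8$ of these events have label less than $i$.**

On each of the $p$ paths, the decoder can find the first vertex $z$ with $\lambda(z)<i$, if there is one. Call $z$ *usable* if its path is good and the first event $e(z)$ of that path has label less than $i$.

A usable vertex $z$ occurs no later than $e(z)$ on its path. Therefore $z\in R(v)$, $e(z)\in E(z)$, and $h(z)\le i-1$. There are at least $p/8$ usable vertices, and their events $e(z)$ are distinct.

*The calls.* Make passes $\ell=j,j-1,\dots,0$. In pass $\ell$, scan the usable vertices in list order, and clear each one whose current size $s$ is at least $2^\ell$. To clear $z$, put
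$$i'=\min\{i-1,\lfloor\log s\rfloor+1\}$$
and call $(z,i',\min\{\lambda,i'\})$. This task is valid because $h(z)\le i'$.

Let $M_\ell$ be the number of events cleared in pass $\ell$, which the decoder can count. Stop after the first pass with
$$M_\ell\ge\frac p{56}\,2^{-\ell/4}. \tag{5}$$
Such a pass exists. Otherwise all passes are made, and after pass 0 every event $e(z)$ has been cleared. This gives $p/8\le\sum_\ell M_\ell<7p/56$, a contradiction.

After stopping, finish by calling $(v,i,\lambda)$, which is still valid. From now on, $\ell$ denotes the last pass made.

*The gain.* The event sets of the calls partition the original set $E(v)$. By (2) and the subadditivity of the square root,
$$\text{gain}\ge\Gamma:=\sum s\,2^{-i'/4},$$
where the sum runs over the calls made in the passes. Since $2^{i'}\le2s$, each term satisfies
$$s\,2^{-i'/4}\ge2^{-1/4}s^{3/4}. \tag{6}$$

We claim that
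$$\Gamma\ge\frac p{67}\,2^{-\ell/2}. \tag{7}$$
Suppose first that $\ell<j$ or $\ell=j=i-1$. Then every call in pass $\ell$ has $i'\le\ell+1$. When $\ell<j$, this is because the preceding pass left every usable vertex with size less than $2^{\ell+1}$. So $\Gamma\ge M_\ell\,2^{-(\ell+1)/4}$, and (7) follows from (5).

In the remaining case, $\ell=j=\lfloor\log p\rfloor$. By (5), the pass makes at least one call. That call has $s\ge2^\ell>p/2$, and (7) follows from (6).

*The overhead.* At the start of pass $a$, the encoder names the paths whose vertices will be cleared, using Lemma 7 with blocks of length $2^a$. The block terminators of all passes cost
$$\sum_{a=\ell}^j\lceil p\,2^{-a}\rceil\le4p\,2^{-\ell}$$
bits. A call of size $s$ costs at most $\log s+1$ bits in that code, at most $\log s+2$ bits for $i'$ in unary, and the one bit that precedes every call. By (6), this is at most
$$2\log s+4\le4s^{3/4}\le5s\,2^{-i'/4}.$$

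Add the two bits for the case, the description from Lemma 6, and the bit before the final call. By (7),
$$\text{overhead}\le17p\,2^{-\ell/2}+5\Gamma\le(17\cdot67+5)\Gamma=1144\,\Gamma.$$

So (3) holds in every case. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** Let $i_0$ be the least nonnegative integer with $2^{i_0}>2|W|$, and let $\lambda_0$ be constantly $i_0$. Every task $(v,i_0,\lambda_0)$ is valid. While some terminal $t$ lies outside $U$, clear the first such $t$ by Lemma 8. This costs at most $1200\cdot16\,s(t)$ bits.

Each event is cleared at most once, so the total is at most
$$19200\,|W\cup X|\le38400\,|W|$$
bits. At the end $W\subseteq U$. By Lemma 4(c), a vertex of $X\setminus U$ would have a path to a terminal outside $U$. Hence $X\subseteq U$, and the decoder knows $X$. It maps $X$ back to the original graph as in Section 2.

Each call reads at least two bits, so there are $O(|W|)$ calls. Outside its recursive calls, each performs polynomially many (in $|W|$) flow computations and graph searches. This gives the stated time bound on the correct string. On other strings, the decoder aborts if it exceeds that bound or meets an undefined instruction. ∎

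**Proof of Theorem 1.** Given an FVS $W$ of size at most $k+1$, run the decoder on all strings of length at most $40000|W|$. Keep a smallest output that is an FVS. By Theorem 2, this finds a minimum FVS in time $2^{O(k)}(n+m)$ and polynomial space.

Next suppose that we are given an FVS $\widehat W$ of any size. Start from the acyclic graph $G-\widehat W$ and restore the vertices of $\widehat W$ one at a time. At each step, the previous minimum FVS together with the new vertex is an FVS, so we can compute a new minimum FVS. Reject if its size exceeds $k$. This takes time $2^{O(k)}(n+m)|\widehat W|$. Taking $\widehat W=V$ already solves DFVS in time $2^{O(k)}n(n+m)$.

To remove the extra factor $n$, we use the DFVS case of [9, Theorem 2], which says the following. Let $F(k)\ge k$, and let $F(k)\ge\delta F(k-1)$ for a constant $\delta>1$. Suppose that, given an FVS $\widehat W$, one can find a minimum FVS, or conclude that its size exceeds $k$, in time $O(F(k)(n+m)|\widehat W|)$. Then DFVS can be solved in time $O(F(k)\,k\,(n+m))$. The reduction is deterministic and uses polynomial space. We apply it with $F(k)=C^k$ for a large constant $C$.

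For DFAS, replace each vertex by $k+1$ copies. Replace each arc $uv$ by a new vertex with arcs from all copies of $u$ and arcs to all copies of $v$. A feedback arc set gives an FVS of the same size. Conversely, an FVS of size at most $k$ misses a copy of every original vertex, so the arcs it represents form a feedback arc set. The new graph has size $O((k+1)(n+m))$. ∎

## 7. The lower bound

We use the *selector* of Kundu, Lokshtanov, Panolan, Ramanujan, Saurabh and Zehavi [6, Lemma 3.1]. For every $d\ge0$, one can construct in time $O(2^d)$ a digraph with a root, $2^d$ designated leaves, and $5d$ vertex-disjoint cycles, such that:

- after any FVS of size at most $5d$ is deleted, the root survives and reaches some leaf;
- for each leaf, there is an FVS of size $5d$ whose deletion makes it the only leaf reachable from the root.

**Proof of Proposition 3.** We reduce from Clique so that, for a fixed clique size, the new parameter is logarithmic in the input size. This is a known route to such bounds; see for example [14].

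Take a graph with $N$ vertices and at least one edge, and a clique size $q\ge2$. Give the vertices distinct names of $b=\lceil\log N\rceil$ bits.

For each $a\in\{1,\dots,q\}$ and $t\in\{1,\dots,b\}$, create a 2-cycle on vertices $y_{a,t,0}$ and $y_{a,t,1}$. For each pair $a<a'$, create a selector with $d=2b$. Label its leaves with ordered pairs $(u_a,u_{a'})$ of adjacent vertices, using every such pair at least once. For $c\in\{a,a'\}$ and all $t$ and $\beta$, add:

- an arc from $y_{c,t,\beta}$ to the root of this selector;
- an arc to $y_{c,t,\beta}$ from each leaf for which bit $t$ of $u_c$ differs from $\beta$.

Put $k=qb+10b\binom q2\le5q^2b$.

Suppose that $u_1,\dots,u_q$ is a clique. In the 2-cycles, keep the vertices that spell these names and delete the others. In the selector for $a<a'$, delete $10b$ vertices so that it becomes acyclic and its only reachable leaf is labelled $(u_a,u_{a'})$. All out-neighbours of that leaf are deleted, so no cycle survives.

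Conversely, an FVS of size at most $k$ contains exactly one vertex of each 2-cycle and exactly $10b$ vertices of each selector. The surviving vertices $y_{a,t,\beta}$ spell strings $u_1,\dots,u_q$. In the selector for $a<a'$, the root reaches some leaf. A surviving out-neighbour of that leaf would close a cycle, so its label is $(u_a,u_{a'})$. Hence the strings name the vertices of a clique.

Now suppose that DFVS can be solved in time $2^{k/g(k)}n^{O(1)}$. If $g(k)\ge q^2$, then $2^{k/g(k)}\le2^{5b}=O(N^5)$. Otherwise $k$ is bounded by a computable function of $q$. Thus Clique is fixed-parameter tractable, and FPT = W[1]. ∎
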